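\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=15.75cm,totalheight=22.275cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{polyrigidity}{Rigidity theorem for polynomials}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheoremstyle{claimstyle}{}{}{\normalfont}{}{\itshape}{.}{ }{\thmnote{#3}}
\theoremstyle{claimstyle}
\newtheorem*{varclaim}{}
\newenvironment{claim}[1][Claim]{\begin{varclaim}[#1]}{\end{varclaim}}
\newenvironment{remark}[1][Remark]{\begin{varclaim}[#1]}{\end{varclaim}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\P}{\mathcal{P}}
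\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ov}{\overline}

\title[Rigidity of entire functions]{A rigidity theorem for entire functions\\ with bounded postsingular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Yoccoz and of Kozlovski and van Strien, a polynomial with connected Julia set, only repelling cycles and at most finitely many renormalisations is determined by the pattern in which its rational external rays land.

We prove the corresponding theorem for transcendental entire functions with finitely many singular values, all of which have bounded orbits. The role of rays is played by the \emph{filaments} of Benini and Rempe. There is no restriction on the order of growth, on asymptotic values or on local degrees, and the two functions being compared are not assumed to belong to the same parameter space.

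Under the same dynamical hypotheses, but for an arbitrary set of singular values, we show that every orientation-preserving topological conjugacy is affine, and that every point with bounded orbit is the landing point of a filament.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a monic centred polynomial with connected Julia set. All external rays of $p$ at rational angles land, and the \emph{rational lamination} of $p$ records which of them share a landing point. A central problem of polynomial dynamics is to decide when this combinatorial information determines the map. We call $p$ a \emph{Yoccoz polynomial} if all its cycles are repelling and it is not infinitely renormalisable.

\begin{polyrigidity}
Two Yoccoz polynomials with the same degree and the same rational lamination are equal.
\end{polyrigidity}

This is due to Yoccoz in degree two \cite{Hu}, to Avila, Kahn, Lyubich and Shen in the unicritical case \cite{AKLS}, and to Kozlovski and van Strien in general \cite{KvS}.

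Now let $f$ be a transcendental entire function. We write $S(f)$ for its set of singular values, and $\P(f)$ for the \emph{postsingular set}, the closure of the forward orbit of $S(f)$. Boundedness of $\P(f)$ corresponds to connectedness of the Julia set of a polynomial. Under this hypothesis, Benini and Rempe \cite{BR} found a substitute for external rays. They organised the escaping set into connected sets called \emph{filaments}, indexed by sequences (\emph{addresses}) over a countable ordered alphabet, and proved the Douady--Hubbard landing theorem for these. One of their stated motivations was to make puzzle arguments available for all postsingularly bounded entire functions. Our goal is to prove, in their setting, the rigidity theorem that such arguments are designed to reach.

\subsection*{Combinatorial rigidity}
Addresses and their landing points are reviewed in Section~\ref{sec:prelim}.

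\begin{defn}[Combinatorial equivalence]
A \emph{leaf} of $f$ is a pair of distinct periodic or preperiodic addresses whose filaments land at the same point of $\C$. Two postsingularly bounded functions $f$ and $g$ are \emph{combinatorially equivalent} if, for some choice of their alphabets, there is an order-preserving bijection between the alphabets that takes the set of leaves of $f$ onto the set of leaves of $g$.
\end{defn}

A recurrent critical point $c$ is \emph{solenoidal} if, for arbitrarily large $m$, its $\omega$-limit set is the union of $m$ disjoint compact sets that are permuted cyclically.

\begin{defn}[Yoccoz functions]\label{defn:yoccoz}
A postsingularly bounded function $f$ is \emph{infinitely renormalisable} if it has a solenoidal critical point $c$ such that, for every periodic leaf, the sequence recording on which side of the leaf $f^n(c)$ lies is periodic.

A \emph{Yoccoz function} is a transcendental entire function that has bounded postsingular set, has only repelling cycles, and is not infinitely renormalisable.
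\end{defn}

For polynomials with only repelling cycles, this is the usual notion of infinite renormalisability. We state it combinatorially because the little Julia sets of a transcendental function need not be bounded. Observe that recurrent critical points are allowed.

\begin{thm}[Combinatorial rigidity]\label{thm:comb}
Let $f$ and $g$ be combinatorially equivalent Yoccoz functions, each having finitely many singular values. Then $f$ and $g$ are conjugate by an affine map. This map takes the landing point of each periodic filament of $f$ to the landing point of the corresponding filament of $g$.
\end{thm}

We make no function-theoretic assumption relating $f$ and $g$. The number of singular values, their nature as critical or asymptotic values, and the order of growth are therefore all determined by the leaves.

\subsection*{Arbitrary singular sets}
The next two results do not require $S(f)$ to be finite.

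\begin{thm}[Topological rigidity]\label{thm:top}
Let $f$ be a Yoccoz function. If $h\colon\C\to\C$ is an orientation-preserving homeomorphism such that $h\circ f\circ h^{-1}$ is entire, then $h$ is affine.
\end{thm}

\begin{thm}[Landing at bounded orbits]\label{thm:landing}
Let $f$ be a Yoccoz function. Then every point with bounded orbit, and in particular every singular value, is the landing point of a filament at a bounded address.
\end{thm}

For points of hyperbolic sets, the conclusion of Theorem~\ref{thm:landing} is proved in \cite[Theorem~8.2]{BR}, assuming only that $\P(f)$ is bounded. Theorem~\ref{thm:landing} also reaches recurrent critical points, where that kind of expansion is not available.

\subsection*{Earlier work}
Benini \cite{Be} proved combinatorial rigidity for postsingularly bounded exponential maps whose singular value is in the Julia set. In that family, a bounded singular orbit is automatically non-recurrent. Qiu and Wang \cite{QW} constructed puzzles for postcritically bounded cosine maps.

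The closest result to ours is the recent theorem of Drach and Dudko \cite{DD}. They prove rigidity for a class of entire functions that have finite order, no asymptotic values, bounded local degrees and a line complex of uniform width, and whose postcritical set is covered by a given finite Markov puzzle. Theorems~\ref{thm:comb} and~\ref{thm:top} need none of these hypotheses. For example, they apply to Yoccoz functions of the form $\lambda ze^z$, and to Yoccoz functions of infinite order whose escaping sets contain no curves, should these be given. In other respects \cite{DD} goes further. It allows attracting cycles, treats combinatorial equivalence for infinite singular sets, and proves that the combinatorial data are realised. We do not address these questions.

\subsection*{Idea of the proof}
An asymptotic value is an obstacle to the direct use of puzzles, since some puzzle pieces are then mapped with infinite degree. We avoid it by showing that, on any given disc, $f$ is topologically conjugate to a polynomial whose critical values correspond to singular values of $f$. The conjugacy need not be quasiconformal. However, its dilatation is bounded \emph{on average}, and by the Reich--Strebel inequality this is enough to make it quasiconformal on the postsingular set, in the sense of Teichm\"uller theory. We then show that the leaves of $f$ determine its monodromy. It follows that combinatorially equivalent functions can be modelled by the \emph{same} polynomial, and a pullback argument concludes the proof.

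Approximation by polynomials has a long history in this subject; see \cite{MPR} for postsingularly finite functions and \cite{DD} for the class described above. Surgery with unbounded dilatation is familiar from \cite{PZ}. Our use of coding curves follows \cite{Pr,BR}, and our portraits are a version of the critical portraits of \cite{BFH,Ki}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects background on filaments and on Yoccoz polynomials. Polynomial models are constructed in Section~\ref{sec:models}, and their external angles are related to addresses in Section~\ref{sec:angles}. Theorems~\ref{thm:landing} and~\ref{thm:top} are proved in Sections~\ref{sec:landing} and~\ref{sec:top}. In Section~\ref{sec:leaves} we recover the monodromy from the leaves, and Section~\ref{sec:comb} completes the proof of Theorem~\ref{thm:comb}.

\subsection*{Notation and preliminaries}
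We write $D(z,r)$ for the disc of radius $r$ around $z$, and $D_r=D(0,r)$. All homeomorphisms preserve orientation. Paths are concatenated from left to right, and monodromy acts on the right. For a finite set $Y$, we use freely that the isotopy class of a homeomorphism of the plane relative to $Y$ is determined by its action on $\pi_1(\C\setminus Y)$.

\section{Filaments and polynomials}\label{sec:prelim}

\subsection*{Addresses and coding curves}
Let $f$ be a transcendental entire function with $\P(f)$ bounded. As in \cite[Sections~2 and~3]{BR}, choose a large disc $D\supset\P(f)$ and an arc $\delta$ that joins $\partial D$ to $\infty$ outside the closure of $f^{-1}(\C\setminus\ov D)$. Set $W_0=\C\setminus(\ov D\cup\delta)$. The \emph{alphabet} $\A$ is the set of components of $f^{-1}(W_0)$. It is ordered counterclockwise at infinity, starting from $\delta$, and has no first or last letter. An \emph{address} is a sequence $s=s_0s_1\dots$ of letters; it is \emph{bounded} if it uses finitely many letters. Addresses are ordered lexicographically, and $\sigma$ denotes the shift.

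The first $n$ letters of $s$ determine a component $\tau_n(s)$ of $f^{-n}(W_0)$, called a \emph{tail} of level $n$, and an inverse branch $f_s^{-n}\colon W_0\to\tau_n(s)$. The filament at a bounded address $s$ \emph{lands} at $z$ if $f_s^{-n}(\zeta)\to z$ for one, and hence every, $\zeta\in W_0$ \cite[Section~6]{BR}. We then also say that $s$ lands at $z$. Enlarging $D$ changes neither the filaments nor their landing points \cite[Observation~4.12, Corollary~6.6]{BR}.

Fix an arc $\beta\subset W_0$ from a point $\zeta$ to $\infty$, disjoint from $f(\ov D)$. Its preimage $\beta_a$ in a letter $a$ lies in $W_0$ and starts at a point $\zeta_a$. Thus we may identify $\A$ with $f^{-1}(\zeta)$. Choose an arc $\gamma_a\subset W_0$ from $\zeta$ to $\zeta_a$. The \emph{edges}
\[ e_n(s)=f_s^{-n}(\gamma_{s_n}),\qquad n\geq0, \]
join $f_s^{-n}(\zeta)$ to $f_s^{-(n+1)}(\zeta)$, and together they form the \emph{coding curve} $C_s\subset\C\setminus\P(f)$. Note that $C_s$ consists of $\gamma_{s_0}$ followed by the lift of $C_{\sigma(s)}$ that starts at $\zeta_{s_0}$.

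We use the following results of \cite{BR}.
\begin{enumerate}[(F1)]
\item\label{F:shrink} If $X\subset W_0$ is bounded, then the spherical diameter of $f_s^{-n}(X)$ tends to zero as $n\to\infty$, uniformly in $s$. (Apply \cite[Corollary~6.3]{BR} to a finite chain of discs covering $X$ in logarithmic coordinates.) In particular, $s$ lands at $z$ if and only if $C_s$ converges to $z$.
\item\label{F:periodic} Every periodic address lands at a periodic point, and only finitely many bounded addresses land at that point \cite[Theorem~8.1, Lemma~9.2]{BR}.
\item\label{F:tails} Only finitely many tails of a given level meet a given compact set. Moreover, there is a bounded Jordan domain $V_*$ with the following properties. The spherical diameters of the components of $f^{-n}(V_*)$ tend uniformly to zero. For all $s$ and $n\geq1$, one of these components, $V_n(s)$, meets $\tau_n(s)$ and satisfies $\tau_{n+1}(s)\subset\tau_n(s)\cup V_n(s)$ \cite[Proposition~3.5, Corollary~6.3, Lemma~6.10]{BR}.
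\end{enumerate}
If $s$ lands at $z\notin S(f)$, then the addresses $as$, for $a\in\A$, land at the preimages of $z$, one at each. In any case, only finitely many of them land at a given point. So by~\ref{F:periodic}, each point of $\C$ is the landing point of at most finitely many preperiodic addresses. (From now on, ``preperiodic'' includes ``periodic''.)

A leaf $\ell$ with addresses $x<y$ determines a closed curve $\lambda_\ell=C_y\cdot C_x^{-1}$. In Definition~\ref{defn:yoccoz}, the \emph{side} of $\ell$ on which a point of $\P(f)$ lies means the winding number of $\lambda_\ell$ around that point.

\subsection*{Yoccoz polynomials}
Besides the rigidity theorem stated in the introduction, we need the following. Both results are contained in \cite[Theorems~1.1 and~1.3 and their proofs]{KvS}; see also \cite{CDKS}.

\begin{thm}[Kozlovski--van Strien]\label{thm:KvS}
The Julia set $J(p)$ of a Yoccoz polynomial is locally connected, hence a dendrite, and supports no invariant line field. The pieces of a puzzle formed from finitely many cycles shrink to points. In particular, every non-degenerate continuum in $J(p)$ contains an iterated preimage of one of these cycles.
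\end{thm}

\begin{lem}[Preperiodic points on arcs]\label{lem:arcs}
Let $p$ be a Yoccoz polynomial. Then every arc $I\subset J(p)$ contains preperiodic points from infinitely many grand orbits.
\end{lem}
\begin{proof}
A locally connected Julia set has no wandering continua \cite{BlL}. So there are $i\geq0$ and $m\geq1$ such that $X=\bigcup_{n\geq0}p^{i+nm}(I)$ is connected. Then $\ov X$ is a dendrite, mapped into itself by $p^m$, and all periodic points of this map are repelling. By \cite[Theorem~3.7]{BO}, a self-map of a dendrite whose periodic points are weakly repelling has infinitely many periodic cutpoints. Every cutpoint of $\ov X$ belongs to the dense connected subset $X$.
\end{proof}

\begin{lem}[Uniform shrinking]\label{lem:shrinking}
Let $p$ be a Yoccoz polynomial, and let $d_n(\eps)$ be the supremum of the diameters of the components of $p^{-n}(D(z,\eps))$, over $z\in J(p)$. Then $\sup_nd_n(\eps)\to0$ as $\eps\to0$. Moreover, $d_n(\eps)\to0$ as $n\to\infty$ if $\eps$ is sufficiently small.
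\end{lem}
\begin{proof}
If the first claim fails, then there are components $X_i$, corresponding to radii $\eps_i\to0$ and times $n_i$, that converge to a non-degenerate continuum $X\subset J(p)$. Take an arc in $X$, and two preperiodic points in its interior from different grand orbits. At each of these points, some pair of rays separates the ends of the arc, and $X_i$ meets the closures of both pairs for large $i$. The forward orbits of the two closed pairs are disjoint closed sets. This contradicts the fact that the sets $p^{n_i}(X_i)$ accumulate only on $J(p)$ and have diameters tending to zero.

The cycles in Theorem~\ref{thm:KvS} are repelling. So there is $\eps_0>0$ such that every non-degenerate continuum in $J(p)$ has an iterate of diameter greater than $\eps_0$. Choose $\eps$ with $\sup_nd_n(\eps)\leq\eps_0$. Any Hausdorff limit of components with $n_i\to\infty$ lies in $J(p)$, and all its iterates have diameter at most $\eps_0$. Hence it is a point.
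\end{proof}

\subsection*{Portraits}
Let $p$ be a Yoccoz polynomial of degree $d$. Suppose that the rays at angles $0<\theta_1<\dots<\theta_k<1$ land at distinct points $v_1,\dots,v_k$, among which are all critical values. Take a base point far out on the ray at angle $0$. Its preimages lie on the rays at angles $a/d$, and we label them by the \emph{digits} $a=0,\dots,d-1$.

The \emph{leg} at angle $\theta\in(0,1)$ is the path that follows the equipotential from the base point counterclockwise to angle $\theta$, and then descends the ray. Let $\omega_j$ be the loop that follows the leg at $\theta_j$, goes once around $v_j$, and returns. The \emph{portrait} consists of the angles $\theta_j$, together with the permutations of the digits induced by the loops $\omega_j$.

Let $T$ be the union of the closed rays at angles $\theta_j$. For each digit $b$, let $g_b$ be the branch of $p^{-1}$ on $\C\setminus T$ that takes the base point to $b$. Its image is the \emph{sheet} $b$. If $\theta=(a+\theta')/d$ and $\theta_j<\theta'<\theta_{j+1}$, then the ray at angle $\theta$ lies in the sheet
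\begin{equation}\label{eqn:sheet}
 b=a\cdot\omega_j\cdots\omega_1 .
\end{equation}
(For $\theta'<\theta_1$ the product is empty, and for $\theta'>\theta_k$ we take $j=k$.) If no forward image of an angle is one of the $\theta_j$, its \emph{itinerary} is the sequence of sheets that its ray visits. By~\eqref{eqn:sheet}, this depends only on the portrait.

\begin{lem}[Itineraries]\label{lem:itineraries}
\mbox{}
\begin{enumerate}[(a)]
\item Rays with the same itinerary land together. Conversely, all rays landing at a point whose orbit avoids $v_1,\dots,v_k$ have the same itinerary.
\item Two Yoccoz polynomials having a common portrait are equal.
\end{enumerate}
\end{lem}
\begin{proof}
Each $g_b$ extends continuously to the tips $v_j$ of the slits, and so defines a continuous self-map of $J(p)$. Cover $J(p)$ by $M$ connected sets of diameter less than $\eps$, where $\eps$ is small. The image of $J(p)$ under a composition of $n$ of the maps $g_b$ is connected, and so has diameter at most $Md_n(\eps)$. This tends to zero, which proves the first half of~(a). The second half is clear.

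Let $p$ and $q$ have a common portrait. Suppose that two rational rays land at the same point $w$ for $p$, but at different points for $q$. The arc in $J(q)$ between these points has uncountably many interior points whose orbits avoid the marked points. Each of them carries a pair of rays separating the two given rays. By~(a), each such pair also lands together for $p$, necessarily at $w$. This is impossible, since only finitely many rays land at a preperiodic point. By symmetry, $p$ and $q$ have the same rational lamination, and hence $p=q$.
\end{proof}

\section{Polynomial models}\label{sec:models}

In this section we assume only that $f$ is transcendental and that $\P(f)$ is bounded. For $R_0\geq1+\max_{w\in\P(f)}|w|$, set
\[ K=K(R_0)=\{z\colon |f^n(z)|\leq R_0\text{ for all }n\geq0\}. \]
This set is compact, forward-invariant and, by the maximum principle, full. It contains every point whose orbit stays within distance $1$ of $\P(f)$.

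\begin{defn}[Models]
Let $\Delta\supset\ov D$ be a disc. A \emph{model} of $f$ on $\Delta$ consists of a polynomial $p$ and a homeomorphism $\phi\colon\C\to\C$ such that $\phi\circ f=p\circ\phi$ on $\Delta$, and such that all critical values of $p$ belong to $\phi(S(f))$. We also refer to $F=\phi^{-1}\circ p\circ\phi$ as the model.

The model is \emph{quasiconformal over $K$} if some quasiconformal homeomorphism of $\C$ agrees with $\phi$ on $K$ and is isotopic to $\phi$ relative to each finite subset of $K$.
\end{defn}

So $F$ is a topological polynomial that agrees with $f$ on $\Delta$. The postcritical set of $p$ is contained in $\phi(\P(f))$, and hence $J(p)$ is connected. A statement holds for \emph{all large models} if it holds for all models on some sufficiently large disc.

A \emph{completion} of $f$ on a disc $\Delta$ consists of a polynomial $p_0$ with all critical values in $S(f)$, and a conformal embedding $\psi\colon\Delta\to\C$ with $p_0\circ\psi=f$. Unlike a model, a completion is not a dynamical object.

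\begin{lem}[Existence of completions]\label{lem:completion}
The function $f$ has a completion on every disc $\Delta$.
\end{lem}
\begin{proof}
Write $S=S(f)$, and choose $R$ with $S\cup f(\ov\Delta)\subset D_R$. Call a segment $[v,w]$ \emph{shortest} if $w\in\ov{D_R}\setminus S$, $v\in S$ and $|w-v|=\dist(w,S)$. Let $Z$ be the union of $\ov\Delta$ and all lifts under $f$, starting in $\ov\Delta$, of the final parts $[u,w]$ of shortest segments.

The set $Z$ is connected, and it is bounded. Indeed, an initial piece of such a lift, over a segment of some fixed small length, stays close to $\ov\Delta$. The rest of the segment has bounded length and lies in a fixed compact subset of $\C\setminus S$, over which $f$ is a covering. Also, a point in the interior of a shortest segment has a unique nearest point in $S$. Hence $Z$ contains all lifts of final parts of shortest segments that start in $Z$.

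Approximate $f$ closely on a disc containing $\ov Z$ by a polynomial $p_0$ that agrees with $f$ to high order at the critical points in this disc. Then $f=p_0\circ\psi$ near $\ov Z$, with $\psi$ conformal. Take the component of $p_0^{-1}(D_{R'})$ containing $\psi(Z)$, for $R'$ slightly larger than $R$, attach a covering of the exterior of $D_{R'}$, and uniformise. In this way we may assume that all critical values of $p_0$ lie in $\ov{D_R}$.

Suppose that some critical point $c$ of $p_0$ has its value $w$ outside $S$. Choose $c$ with $\dist(w,S)$ minimal, and a shortest segment $[v,w]$. There is no critical value in the interior of this segment. Its lifts at $c$ form a star, since the preimage of an arc under a polynomial contains no closed curve. The star is disjoint from $\psi(Z)$. Otherwise, the property of $Z$ noted above would give $c\in\psi(Z)$, although $w$ is not a critical value of $f$.

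Cut the plane along the star, and glue together the two sides of each sector at $c$. The result is again a plane, with a branched covering of the same degree, in which the branch point $c$ has been replaced by one over $v$. After uniformising we obtain a new polynomial. The embedding of $Z$ persists, with the same local degrees, and there are fewer critical points with values outside $S$. Finitely many such steps give a completion.
\end{proof}

\begin{thm}[Existence of models]\label{thm:models}
For every $K=K(R_0)$ and every disc $\Delta\supset\ov D$, there is a larger disc with the following property. For each completion $(p_0,\psi)$ on the larger disc, there is a model $F$ on $\Delta$ that is quasiconformal over $K$. Moreover, $F=p_0\circ\Psi$ for a homeomorphism $\Psi$ of $\C$ that agrees with $\psi$ on $\Delta$.
\end{thm}

The proof occupies most of the remainder of this section.

\subsection*{A quasiregular polynomial-like map}
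Let $r$ be large, and put
\[ R=\max_{|z|=r}|f(z)|,\qquad U=D_r,\qquad V=D_R,\qquad A=U\setminus D_{r/2}. \]
Since $f$ is transcendental, we may assume that $R\geq r^3$ and that $|f|<R/2$ on $D_{r/2}\supset\Delta\cup K$. Let $(p_0,\psi)$ be a completion on $D_{2r}$.

The Jordan domain $p_0^{-1}(V)$ contains $\psi(U)$, and its boundary meets $\psi(\partial U)$. Let $\eta\colon U\to p_0^{-1}(V)$ be conformal, with $\eta(0)=\psi(0)$. By Koebe's theorems, the univalent map $\eta^{-1}\circ\psi\colon U\to U$ has derivative at least $1/16$ in modulus at $0$. After rescaling, such maps form a compact family. So there are an absolute constant $L$ and an $L$-bi-Lipschitz homeomorphism $e\colon U\to U$ that agrees with $\eta^{-1}\circ\psi$ on $D_{r/2}$. Define
\[ F_0=p_0\circ\eta\circ e\colon U\to V. \]
This is a proper $L^2$-quasiregular map. It agrees with $f$ on $D_{r/2}$, and its critical values are in $S(f)$.

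Let $\mu_0$ be the standard conformal structure. Let $\mu_{n+1}$ equal $F_0^*\mu_n$ on $U$ and $\mu_0$ elsewhere. Let $\phi_n(z)=z+o(1)$ be the quasiconformal map of the plane that integrates $\mu_n$. Its dilatation at $z$ is at most
\[ k_n(z)=L^{2N_n(z)},\qquad N_n(z)=\#\{0\leq j<n\colon F_0^j(z)\text{ is defined and belongs to }A\}. \]
An orbit may visit $A$ many times, so the functions $k_n$ are not uniformly bounded. However, an orbit that comes near $A$ is much more likely to leave $U$ than to enter $A$. The next lemma makes use of this.

Set $\Omega=D_{R/2}\setminus K$, and note that $k_n=1$ outside $\Omega$. Call an integrable function on $\Omega$ a \emph{density} if it is locally a finite sum of moduli of holomorphic functions. Integrals are taken with respect to area.

\begin{lem}[Mean dilatation]\label{lem:mean}
If $r$ is sufficiently large, then $\int_\Omega k_nu\leq2\int_\Omega u$ for all $n$ and all densities $u$.
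\end{lem}
\begin{proof}
Let $m_n\geq1$ be the best constant in this inequality, so that $m_0=1$. We show that $m_n\leq1+Cm_{n-1}/\log r$, which proves the lemma. Here and below, constants do not depend on $n$, on $r$ or on the completion.

Let $A'=\{r/4<|z|<r\}$. Let $\Theta$ equal $k_{n-1}\circ F_0$ on $A'$ and $0$ elsewhere. The push-forward of area under the proper holomorphic map $p_0\circ\eta$ is a density on $\Omega$. As $e$ is bi-Lipschitz, it follows that
\begin{equation}\label{eqn:theta}
 \int\Theta\leq Cm_{n-1}r^2 .
\end{equation}
Let $E_j$ be the set of $z$ such that $f^i(z)\in\ov{D_{r/4}}$ for $i<j$ and $f^j(z)\in A'$. Then
\[ k_n\leq1+L^2\sum_{j\geq0}\mathbf 1_{E_j}\cdot\Theta\circ f^j . \]

First consider the term $j=0$. The function $|z|^2u(z)$ is subharmonic on the annulus $\{R_0<|z|<R/2\}$, so its means over circles form a non-negative convex function of $\log|z|$. A convex function is at most its average over any interval centred at the given point. Hence the integral of $u$ over $\{r/8<|z|<2r\}$ is at most $C\int_\Omega u/\log r$. The sub-mean value inequality and~\eqref{eqn:theta} now give
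\[ \int\Theta u\leq\frac{Cm_{n-1}}{\log r}\int_\Omega u . \]

Now let $j\geq1$, and let $X$ be a component of $f^{-j}(\{|w|>R_0\})$. There is a conformal isomorphism $\Lambda$ from $X$ to the half-plane $\HH=\{\re\xi>\log R_0\}$, with $\exp\circ\Lambda=f^j$. Let $\kappa>0$ be a small constant. Tile a vertical strip by squares $Q$ of side $\kappa\log r$, centred on the line $\re\xi=\log r$. The sets $Z=\Lambda^{-1}(Q)$ cover $X\cap E_j$. We keep only those that meet $E_j$.

For $i<j$, the map $f^i\circ\Lambda^{-1}$ is univalent on $\HH$, omits $K$, and sends some point of $Q$ into $\ov{D_{r/4}}$. By Koebe's theorems, it maps the doubled square $2Q$ into $D_{r/2}$, provided that $\kappa$ was chosen small enough. This has two consequences.

First, $\Lambda^{-1}(2Q)\subset\Omega$. So the quasihyperbolic diameter of $Z$ in $\Omega$ is bounded by a constant $C_0$. Let $u^\sharp(z)$ be the supremum of $u$ over the quasihyperbolic ball of radius $C_0$ around $z$. Using the sub-mean value inequality on Whitney squares, we see that $\int_\Omega u^\sharp\leq C\int_\Omega u$.

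Second, let $Z^*\subset Z$ correspond to the right half of $Q$. Points of $Z^*$ leave $D_{r/2}$ for the first time at time $j$. So the sets $Z^*$, taken over all $j$, $X$ and $Q$, have disjoint interiors.

By~\eqref{eqn:theta}, the integral of $\Theta\circ\exp$ over $Q$ is at most $Cm_{n-1}\log r$, whereas $Q$ has area $(\kappa\log r)^2$. Since $\Lambda^{-1}$ has bounded distortion on $Q$,
\[ \int_Z(\Theta\circ f^j)\,u\leq\frac{Cm_{n-1}}{\log r}\cdot\area(Z^*)\cdot\sup_Zu\leq\frac{Cm_{n-1}}{\log r}\int_{Z^*}u^\sharp . \]
Summing over all $Z$ completes the proof.
\end{proof}

\subsection*{Convergence}
We now fix $r$, and allow constants to depend on it.

\begin{proof}[Proof of Theorem~\ref{thm:models}]
The \emph{Reich--Strebel inequality} \cite[Chapter~4]{GL} implies the following. If a quasiconformal map has pointwise dilatation at most $k$, then the least dilatation in its isotopy class relative to a finite set $Y$ is at most $\sup\int k|q|$. The supremum is over quadratic differentials $q$ of norm one with at most simple poles, all in $Y$. If $Y\cap\Omega=\emptyset$, then $|q|$ is a density, and Lemma~\ref{lem:mean} bounds this dilatation by $2$ for $\phi_n$.

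Letting $Y$ increase and using compactness, we obtain a $2$-quasiconformal map $\psi_n$ that agrees with $\phi_n$ outside $\Omega$. It is isotopic to $\phi_n$ relative to the union of $\{|z|\geq R/2\}$ and any finite subset of $K$.

\begin{claim}[Claim 1]
The maps $\phi_{n+1}\circ\phi_n^{-1}$ converge uniformly to the identity.
\end{claim}
These maps are $L^2$-quasiconformal, and conformal outside $\phi_n(F_0^{-n}(A))$. So it suffices to show that the area of this set tends to zero. Let $H=\{R/2<|z|<3R/4\}$ and $a_n=\area\phi_n(F_0^{-n}(H))$. The map $F_0^n\circ\phi_n^{-1}$ is holomorphic, with critical values in $K$. Koebe's theorem, applied to its inverse branches, gives $\area\phi_n(F_0^{-n}(A))\leq Ca_n$.

Let $m\geq n\geq1$. Lift $\psi_{m-n}$ under the holomorphic maps $F_0^n\circ\phi_n^{-1}$ and $\phi_{m-n}\circ F_0^n\circ\phi_m^{-1}$. The lift is $2$-quasiconformal, and agrees with $\phi_m\circ\phi_n^{-1}$ over $V\setminus D_{R/2}$. The latter map is conformal outside $\phi_n(F_0^{-n}(U))$. So we obtain a normalised $2$-quasiconformal map of the plane that takes $\phi_n(F_0^{-n}(H))$ onto $\phi_m(F_0^{-n}(H))$. By the area distortion theorem \cite{As}, the area of the latter set is at least $c\,a_n^{\nu}$, for constants $c,\nu>0$. For fixed $m$ and $n=1,\dots,m$, these sets are disjoint subsets of $\phi_m(U)\subset D_{2r}$. Thus $\sum_na_n^\nu<\infty$, and Claim~1 follows.

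\smallskip
By Lemma~\ref{lem:mean} with $u=1$,
\[ \int_{\phi_n(V)}\|D\phi_n^{-1}\|^2\leq\int_Vk_n\leq2\area(V). \]
Homeomorphisms with bounded Dirichlet integrals, normalised as ours are, form an equicontinuous family by the Courant--Lebesgue lemma. So along a subsequence, $\phi_n^{-1}$ converges uniformly to a continuous surjection $\pi$. By Claim~1, $\phi_{n+1}^{-1}$ has the same limit. As $\pi$ is a limit of homeomorphisms, its fibres are continua, preimages of discs are simply connected domains, and $\pi^{-1}(K)$ is full.

The maps $\phi_n\circ F_0\circ\phi_{n+1}^{-1}$ are holomorphic and uniformly bounded. Along a further subsequence, they converge to a holomorphic map
\[ P\colon\pi^{-1}(U)\to\pi^{-1}(V)\qquad\text{with}\qquad\pi\circ P=F_0\circ\pi . \]
This map is proper, and hence polynomial-like. Its critical values lie in $\pi^{-1}(S(f))$.

\begin{claim}[Claim 2]
The map $\pi$ is injective.
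\end{claim}
Let $z\in K$ and $\eps<1/2$. Apply Lemma~\ref{lem:mean} to the density $u(w)=|w-z|^{t-2}$, where $t=1/\log(1/\eps)$. We obtain
\[ \int_{\eps<|w-z|<1}\frac{k_n(w)}{|w-z|^2}\leq C\log\frac1\eps . \]
By the length--area inequality, the image of this annulus under $\phi_n$ has modulus at least $c\log(1/\eps)$. So the maps $\phi_n$ are equicontinuous at $z$, and the fibre $\pi^{-1}(z)$ is a point.

Let $U'=F_0^{-1}(D_{R/2})$. On $\C\setminus\ov{U'}$ all $\phi_n$ are $L^2$-quasiconformal, so the fibres over this set are points as well. If the fibre over $F_0(z)$ is a point, then so is the fibre over $z$, because $P$ is non-constant.

It remains to consider a point $z$ whose orbit stays in $\ov{U'}$ and never enters $K$. By the choice of $K$, this orbit accumulates at some point outside $\P(f)$. Let $W'\Subset W\subset V\setminus\P(f)$ be discs around that point. Then, for infinitely many $j$, the fibre $\pi^{-1}(z)$ lies in the image of $\pi^{-1}(W')$ under a branch of $P^{-j}$ defined on $\pi^{-1}(W)$. If the fibre is not a point, these branches have a non-constant limit. By the classification of Fatou components, the orbit of the fibre then enters a Siegel disc of $P$. The boundary of this disc lies in the postcritical set, so the disc is contained in the full set $\pi^{-1}(K)$. This contradicts the choice of $z$, and proves Claim~2.

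\smallskip
Thus $\phi=\pi^{-1}$ is a homeomorphism, and it is the uniform limit of a subsequence of the $\phi_n$. A limit of the corresponding maps $\psi_n$ is $2$-quasiconformal, agrees with $\phi$ on $K$, and is isotopic to $\phi$ relative to each finite subset of $K$.

The polynomial-like map $P\colon\phi(U')\to\phi(D_{R/2})$ has analytic boundary curves. By the straightening theorem \cite{DH}, it is conjugate to a polynomial $p$ by a quasiconformal homeomorphism of the plane. Composing $\phi$ with this homeomorphism, we obtain a model $F$ that agrees with $F_0$ on $U'\supset D_{r/2}$ and is quasiconformal over $K$. Finally, $F$ and $p_0$ are unbranched coverings of the same degree over $\C\setminus D_{R/2}$. So $\eta\circ e|_{U'}$ extends to a homeomorphism $\Psi$ with $F=p_0\circ\Psi$.
\end{proof}

\begin{cor}[Compatible models]\label{cor:compatible}
Let $f$ and $g$ be postsingularly bounded, and suppose that $h\circ f=g\circ h_1$ for homeomorphisms $h$ and $h_1$ of $\C$. Then, on any given large discs $\Delta$ and $\Delta'$, there are models $F$ of $f$ and $G$ of $g$ that are quasiconformal over $\P(f)$ and $\P(g)$, or over any given sets of the form $K(R_0)$, and that satisfy
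\[ h\circ F=G\circ H \]
for a homeomorphism $H$ that agrees with $h_1$ on $\Delta$.
\end{cor}
\begin{proof}
We may assume that $\Delta'\supset h_1(\Delta)$. Take a completion $(p_0,\psi)$ of $f$ on a very large disc. By uniformisation, $h\circ p_0=q_0\circ H_0$ for a polynomial $q_0$ and a homeomorphism $H_0$. Then $q_0$ and $H_0\circ\psi\circ h_1^{-1}$ form a completion of $g$ on a very large disc. Theorem~\ref{thm:models} gives models $F=p_0\circ\Psi$ and $G=q_0\circ\Psi'$. Set $H=(\Psi')^{-1}\circ H_0\circ\Psi$.
\end{proof}

\section{Addresses and angles}\label{sec:angles}

From now on, $f$ is a Yoccoz function. We use $\phi^{-1}$ to transfer the rays and equipotentials of a model to the plane of $f$.

\begin{lem}[Cycles of models]\label{lem:cycles}
In all large models, every cycle of $p$ is repelling.
\end{lem}
\begin{proof}
Attracting, parabolic and Cremer cycles lie in the postcritical set, and Siegel discs are bounded by it. So any non-repelling cycle of $p$ lies in the full set $\phi(K)$. If $K\subset\Delta$, then $p$ is topologically conjugate to $f$ near such a cycle. But being repelling is a topological property \cite[Section~8]{Mi}.
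\end{proof}

Let $B\subset\A$ be finite. In a large model, $\zeta_a\in F^{-1}(\zeta)$ for all $a\in B$. So every $x\in B^\N$ has a coding curve $C^F_x$, defined by lifting the arcs $\gamma_a$ under $F$ instead of $f$. If it converges to $z$, we say that $x$ \emph{lands at $z$ in the model}. The model \emph{contains} $x$ if all the curves $C_{\sigma^n(x)}$ lie in $\Delta$; in this case $C^F_x=C_x$. A preperiodic address that lands in $\C$ is contained in all large models.

\begin{lem}[Angles of addresses]\label{lem:angles}
Let $B\subset\A$ be finite. In every large model, of degree $d$ say, we can label $F^{-1}(\zeta)$ by the digits $0,\dots,d-1$, normalise $p$ to be monic and centred, and choose a \emph{base path} in $\C\setminus\ov D$ from $\zeta$ to the base point on the zero ray, so that the following hold.
\begin{enumerate}[(a)]
\item The first letter of $B$ has digit $1$, and the positive loop around $D$ acts on digits by adding $1$ modulo $d$. The digits of the letters of $B$ are increasing, and less than $d-1$.
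\item The lift of the base path that starts at the digit $a$ ends on the ray at angle $a/d$.
\item For $x\in B^\N$, let $\alpha(x)=\sum_{n\geq0}x_nd^{-n-1}$, where letters are replaced by their digits. Then $C^F_x$ converges if and only if the ray at angle $\alpha(x)$ lands. In this case $C^F_x$ is homotopic, with fixed endpoints, to the base path followed by the leg at angle $\alpha(x)$. The homotopy avoids every forward-invariant subset of $D$, except at the endpoint.
\end{enumerate}
\end{lem}

By~(a), $\alpha\colon B^\N\to(0,1)$ is strictly increasing. Also, the digits are determined by the monodromy of $F$ and the position of the first letter of $B$.

\begin{proof}
The $d$ components of $F^{-1}(\beta)$ avoid $\ov D$. Number their lifts to the universal cover of $\C\setminus\ov D$ consecutively by the integers. For $a\in B$, follow $\gamma_a$, from a fixed lift of $\zeta$, to the curve with number $k_a$. We claim that $k_a$ is increasing in $a$, and that $|k_a-k_b|<d$.

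Choose a Jordan domain $O$ that contains $\ov D$ and the arcs $\gamma_a$, $a\in B$, and whose closure meets each of $\delta$ and $\beta_a$, $a\in B$, in an initial subarc. Only finitely many of the curves $\beta_b$, $b\in\A$, meet $\ov O$. Let $\Delta$ contain $\ov O$, and each of these curves up to its last point in $\ov O$. By uniqueness of lifts, the $F$-lift of $\beta$ starting at $\zeta_a$ then meets $\ov O$ exactly in $\beta_a\cap\ov O$. So we can extend $\delta\cap\ov O$ to an arc to $\infty$ that avoids these lifts and the arcs $\gamma_a$. In the annulus slit along this arc, the lifts occur in the order of their letters. This proves the claim.

Applying the claim to $B$ together with two further letters beyond its last one, and shifting the numbering, we obtain~(a).

Now move the base point far out along $\beta$, to a point $\zeta^*$ in the basin of infinity. The correspondingly extended arcs $\gamma_a$ are homotopic, in $\C\setminus\ov D$, to arcs in that basin. In logarithmic B\"ottcher coordinates they join a point $\xi$ to $(\xi+2\pi i(k_a+k))/d$, where $k$ is an integer independent of $a$. Translating this coordinate by $2\pi ik/(d-1)$, which amounts to conjugating $p$ by a rotation, we may assume that $k=0$. Let the base path follow $\beta$ to $\zeta^*$, and then join $\xi$ to the real axis. Then~(b) holds.

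The coding curve for $x$ that is built from the new arcs stays in the basin, at a bounded hyperbolic distance from the ray at angle $\alpha(x)$. The homotopies between $C_x^F$, this curve and the ray can be assembled from iterated lifts of compact families of paths in $\C\setminus\ov D$. By Lemma~\ref{lem:cycles} and the shrinking lemma \cite[Appendix~2]{LM}, the diameters of these lifts tend to zero. This gives~(c).
\end{proof}

\begin{prop}[Models are Yoccoz polynomials]\label{prop:yoccoz}
In all large models, $p$ is a Yoccoz polynomial. Moreover, $J(f)=\C$.
\end{prop}
\begin{proof}
Every solenoidal critical point of $f$ lies in $\P(f)$, so there are only finitely many. For each of them, choose a periodic leaf whose sequence of sides is not periodic. Consider a large model that contains these leaves.

Suppose that $p$ is infinitely renormalisable. Then it has nested little Julia sets, with periods tending to infinity, that contain a solenoidal critical point $c$. (The existence of a recurrent critical point in the nest is a standard consequence of Ma\~n\'e's theorem \cite{Ma}, applied to a deep renormalisation.) As $c$ is in the postcritical set, $\phi^{-1}(c)$ is a solenoidal critical point of $f$. By Lemma~\ref{lem:angles}, its chosen leaf corresponds to a pair of rays landing at a periodic point, and the sides of the leaf are the sides of this pair. The cycle of a sufficiently deep little Julia set avoids this periodic point. Each member of the cycle thus lies on one side of the pair, and the sequence of sides is periodic. This is a contradiction.

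In particular, each set $K(R_0)$ is mapped into the Julia set of some model, and hence has empty interior. By \cite[Corollary~3.3]{BR}, the orbit of a Fatou component of $f$ either meets $K(R_0)$ or converges to it locally uniformly. In both cases, some $K(R_1)$ would have non-empty interior. So $J(f)=\C$.
\end{proof}

\section{Landing at bounded orbits}\label{sec:landing}

The following is a more precise version of Theorem~\ref{thm:landing}. Its proof adapts the argument of \cite[Section~10]{BR}, which builds on \cite{BL}. Expansion is replaced by the shrinking that a model provides.

\begin{prop}[Uniform landing]\label{prop:uniform}
For every $K=K(R_0)$ there are a finite set $B\subset\A$ and a shift-invariant set $\Sigma\subset B^\N$ with the following properties. Every $s\in\Sigma$ lands at a point of $K$, and $e_n(s)$ converges to this point uniformly in $s$. Every point of $K$ is the landing point of some $s\in\Sigma$.

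In particular, all large models contain every address in $\Sigma$.
\end{prop}
\begin{proof}
For $z\in K$, let $U_n(z)$ be the component of $f^{-n}(D(f^n(z),\eps))$ containing $z$. Apply Lemma~\ref{lem:shrinking} to a large model on a disc containing $K$. If $\eps$ is small, we find that $f^n$ maps $U_n(z)$ properly onto $D(f^n(z),\eps)$, and that the diameter of $U_n(z)$ tends to zero uniformly. Choose $m$ such that $U_m(z)\subset D(z,\eps/2)$ for all $z\in K$.

Next choose $N\geq m$ with two properties. First, every disc $D(z,\eps)$, $z\in K$, meets a tail of level $N$; this is possible since $K\subset J(f)$. Second, for $n\geq N$, every component of $f^{-n}(V_*)$ that comes within distance $\eps$ of $K$ has diameter less than $\eps/(2m)$; see~\ref{F:tails}.

Let $\mathcal S_k(z)$ be the set of words of length $N+km$ whose tail meets $U_{km}(z)$. This set is finite by~\ref{F:tails}, and non-empty by the first property of $N$.

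\begin{claim}
Removing the last $m$ letters of $w\in\mathcal S_{k+1}(z)$ gives a word in $\mathcal S_k(z)$.
\end{claim}
Start from a point of $U_{(k+1)m}(z)$ in the tail of $w$. Its image under $f^{km}$ lies in $D(f^{km}(z),\eps/2)$. Now lower the level $n$ of the tail, one step at a time. By~\ref{F:tails}, at each step our point either lies in the next tail $\tau_n(w)$ already, or can be moved into it within $V_n(w)$. In the second case, $f^{km}(V_n(w))$ has diameter less than $\eps/(2m)$. So during all $m$ steps these images stay in $D(f^{km}(z),\eps)$, and the point stays in $U_{km}(z)$. This proves the claim.

\smallskip
Let $\Sigma_z$ be the set of addresses whose prefix of length $N+km$ belongs to $\mathcal S_k(z)$ for every $k$. By K\"onig's lemma, $\Sigma_z\neq\emptyset$. Also $\sigma^m(\Sigma_z)\subset\Sigma_{f^m(z)}$. The union of the sets $\mathcal S_0(z)$, $z\in K$, is finite, and $N\geq m$. Hence all these addresses use letters from one finite set $B$.

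Let $X\subset W_0$ be a bounded set that contains the arcs $\gamma_a$, $a\in B$, and all points of $W_0$ that are images under $f^N$ of points within distance $\eps$ of $K$. If $s\in\Sigma_z$ and $n=N+km$, then $f_s^{-n}(X)$ contains $e_n(s)$ and meets $U_{km}(z)$. By~\ref{F:shrink}, these edges converge to $z$, uniformly in $z$ and $s$. By~\ref{F:shrink} again, so do the fewer than $m$ edges between two consecutive ones. Finally, let $\Sigma$ be the union of the sets $\sigma^i(\Sigma_z)$, for $z\in K$ and $0\leq i<m$.
\end{proof}

\section{Topological rigidity}\label{sec:top}

\begin{lem}[Quasiconformal conjugacies]\label{lem:linefields}
If a quasiconformal map $h$ conjugates $f$ to an entire function, then $h$ is affine.
\end{lem}
\begin{proof}
The conformal structure $\mu$ obtained by pulling back the standard one under $h$ is $f$-invariant. We must show that it is standard.

Suppose first that the set of points whose orbits accumulate somewhere in $\C\setminus\P(f)$ has positive measure. Then $f$ has no invariant line field on $J(f)=\C$, by \cite[Theorem~1.3]{RvS}, and we are done. Otherwise, almost every orbit either tends to infinity or eventually stays within distance $1$ of $\P(f)$. In the latter case it enters $K=K(R_0)$. The escaping set supports no invariant line field, because $S(f)$ is bounded \cite[Theorem~1.2]{Re}. So it remains to consider $\mu$ on $K$.

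Take a large model that is quasiconformal over $K$. This gives a quasiconformal map $\psi$ with $\psi\circ f=p\circ\psi$ on $K$. The derivatives of the two sides agree almost everywhere on $K$. So $\psi$ carries any $f$-invariant conformal structure on $K$ to a $p$-invariant structure on $\psi(K)$, which extends by pulling back to the grand orbit of this set. By Theorem~\ref{thm:KvS}, the resulting structure is standard. This applies both to $\mu$ and to the standard structure, which therefore coincide on $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $g=h\circ f\circ h^{-1}$. For a finite set $Y\subset\C$, let $\kappa(Y)$ be the least dilatation of a quasiconformal map isotopic to $h$ relative to $Y$.

\begin{claim}[Claim 1]
The numbers $\kappa(Y)$, for $Y\subset\P(f)$, are bounded.
\end{claim}
Let $\Sigma$ be as in Proposition~\ref{prop:uniform}. Apply Corollary~\ref{cor:compatible} with $h_1=h$, and let $(p,\phi)$ and $(q,\phi_G)$ be the resulting models $F$ and $G$. If the discs are large enough, then $(q,\phi_G\circ h)$ is a second large model of $f$. It is given by
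\[ F'=h^{-1}\circ G\circ h=F\circ(H^{-1}\circ h), \]
where $H^{-1}\circ h$ is the identity on $\Delta$. So $F$ and $F'$ have the same critical values and the same monodromy, and their digits correspond.

Both models contain $\Sigma$. Choose addresses in $\Sigma$ that land at the critical values. By Lemma~\ref{lem:angles}, they define the same portrait for $p$ and for $q$. By Proposition~\ref{prop:yoccoz} and Lemma~\ref{lem:itineraries}, $p=q$.

For every $s\in\Sigma$, both $\phi$ and $\phi_G\circ h$ take $C_s$ to a curve homotopic to the leg of $p$ at angle $\alpha(s)$. So these two homeomorphisms agree on $\P(f)$, and are isotopic relative to each finite subset of $\P(f)$. Claim~1 follows, since $F$ and $G$ are quasiconformal over the postsingular sets.

\begin{claim}[Claim 2]
For every finite $Y\subset\C$, we have $\kappa(Y)\leq\sup\kappa(f(Y)\cup S')$, where $S'$ ranges over the finite subsets of $S(f)$.
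\end{claim}
Let $(p_0,\psi)$ be a completion of $f$ on $D_\rho$, with set of critical values $S'$. As before, write $h\circ p_0=q_0\circ H_0$, so that $\psi'=H_0\circ\psi\circ h^{-1}$ is conformal on $h(D_\rho)$. We may normalise $\psi$ and $\psi'$ to fix $0$ and $1$. An extremal map for $h$ relative to $f(Y)\cup S'$ lifts to a map with the same dilatation that is isotopic to $H_0$ relative to $\psi(Y)$. As $\rho\to\infty$, the univalent maps $\psi$ and $\psi'$ converge to the identity. On a fixed large disc, they therefore agree with homeomorphisms of the plane whose dilatation tends to $1$. Since $H_0=\psi'\circ h\circ\psi^{-1}$ on $\psi(D_\rho)$, Claim~2 follows.

\smallskip
By induction, the bound from Claim~1 holds for all finite subsets of $\bigcup_nf^{-n}(\P(f))$. This set is dense, because $J(f)=\C$ and $\P(f)$ has at least two points \cite[Proposition~3.1]{BR}. By compactness of quasiconformal maps, $h$ is quasiconformal. Now apply Lemma~\ref{lem:linefields}.
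\end{proof}

\section{Leaves and monodromy}\label{sec:leaves}

For the rest of the paper, $S(f)=\{v_1,\dots,v_k\}$ is finite. Choose addresses $s^j\in\Sigma$ landing at $v_j$, numbered so that $s^1<\dots<s^k$. Let $\omega_j\in\pi_1(\C\setminus S(f),\zeta)$ be the loop that follows $C_{s^j}$, goes around $v_j$, and returns. In every large model, these are the loops of the portrait with angles $\alpha(s^j)$. Hence they generate the fundamental group, and $\omega_k\cdots\omega_1$ is the positive loop around $D$. Similarly, suppose that a leaf $\ell$, with addresses $x<y$, lands outside $S(f)$. In a model containing $\ell$, we see that
\begin{equation}\label{eqn:product}
 \lambda_\ell=\prod_{x<s^j<y}\omega_j ,
\end{equation}
with the factors in decreasing order of address.

A leaf $x<y$ \emph{separates} two other addresses if exactly one of them lies between $x$ and $y$. For bounded addresses $s$ and $t$, we write $s\not\approx t$ if they are separated by infinitely many pairwise disjoint leaves, and $s\approx t$ otherwise. This relation depends only on the ordered alphabet and the set of leaves.

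\begin{prop}[Leaves detect landing in models]\label{prop:separation}
If $s\approx t$, then $s$ and $t$ land together in all large models. If $s\not\approx t$, then they land at different points in all large models.
\end{prop}
\begin{proof}
If $s\not\approx t$, then two of the separating leaves have different landing points. In a model containing both, the rays at $\alpha(s)$ and $\alpha(t)$ are separated by two disjoint closed ray pairs, and so cannot land together.

For the converse, the difficulty is that a pair of rays of a model need not be a leaf of $f$. We first choose a finite alphabet that will control the relevant pairs.

For $B\subset\A$, let $B^+$ be the set of letters that can be reached from $B$ by words of length at most $k$ in the $\omega_j^{\pm1}$. Let $B_0$ be the set of letters occurring in $s$, $t$ and the $s^j$. In any model, the sheets $b$ and $b\cdot u_j$ are adjacent, where
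\[ u_j=(\omega_{j-1}\cdots\omega_1)^{-1}\,\omega_j\,(\omega_{j-1}\cdots\omega_1) \]
is the loop that crosses $T$ once, at the $j$-th ray. The $u_j$ also generate the fundamental group, which acts transitively on $\A$. So there is a finite set $B_1\supset B_0^+$ that is connected under the action of the $u_j$. Put $B=B_1^+$. In all large models, the monodromy of $F$ agrees with that of $f$ for the finitely many words mentioned here, applied to the letters of $B^+$.

Suppose that $s$ and $t$ land at different points in such a model $F$. Let $\Theta$ be the union of the closed rays in the forward orbits of $\alpha(s)$, $\alpha(t)$ and the $\alpha(s^j)$. By~\eqref{eqn:sheet}, $\Theta$ is contained in the union $X$ of the closures of the sheets in $B_1$. The set $X$ is connected.

We exclude finitely many grand orbits of $F$. These are the grand orbits of the landing points of $s$, of $t$, of the $s^j$ and of the zero ray, and of those periodic addresses in $B^\N$ that land, for $f$, on the forward orbit of $S(f)$. (There are finitely many of the latter by~\ref{F:periodic}.) By Lemma~\ref{lem:arcs}, the arc between the landing points of $s$ and $t$ has infinitely many preperiodic interior points $w$ outside these grand orbits. For each such $w$, choose a pair $\ell$ of rays at $w$ that separates the ends of the arc.

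\begin{claim}
Every forward image of the closed pair $\ell$ separates $\Theta$.
\end{claim}
These images are pairs of distinct rays, disjoint from $\Theta$, because the orbit of $w$ avoids the critical points. Suppose that $\Theta$ does not meet one side of $F(\ell')$, where $\ell'$ is one of the pairs. The closure of this side contains no critical value. So it is the homeomorphic image of one closed side of $\ell'$. As $\Theta$ is forward-invariant, it does not meet this side of $\ell'$ either. The claim follows by induction.

\smallskip
Each image of $\ell$ thus meets $X$. It lies in a single sheet, which must therefore belong to $B_1$. By~\eqref{eqn:sheet}, the first digits of its two angles belong to $B$. Hence the angles of $\ell$ are $\alpha(x)$ and $\alpha(y)$, for preperiodic addresses $x,y\in B^\N$.

By Lemma~\ref{lem:itineraries}, these angles have the same itinerary. By~\eqref{eqn:sheet}, the itineraries of $x$ and $y$, read as sequences of letters, are computed from the lexicographic order and the monodromy of $f$. So they are the same in every larger model, and $x$ and $y$ land together in all of these.

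Now the periodic parts of $x$ and $y$ land, for $f$, outside the forward orbit of $S(f)$. Therefore $x$ and $y$ land in $\C$, and some larger model contains them both. It follows that $\{x,y\}$ is a leaf of $f$. It separates $s$ from $t$, and different points $w$ give disjoint leaves. So $s\not\approx t$.
\end{proof}

In particular, $\approx$ is an equivalence relation.

Now let $g$ be a second Yoccoz function with finitely many singular values, combinatorially equivalent to $f$. We identify the two alphabets, and use primes for objects associated to $g$. Choose addresses $t^i\in\Sigma'$ landing at the singular values $v'_i$ of $g$.

\begin{prop}[Leaves determine monodromy]\label{prop:monodromy}
The function $g$ has $k$ singular values, and they can be numbered so that $s^j\approx t^j$. Thus $s^j$ lands at $v'_j$ in all large models of $g$. The loop $\omega'_j\in\pi_1(\C\setminus S(g),\zeta')$ that follows the leg at $s^j$ and goes around $v'_j$ is independent of the large model. The loops $\omega_j$ and $\omega'_j$ induce the same permutation of $\A$.
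\end{prop}
\begin{proof}
By Proposition~\ref{prop:separation}, no two of the $s^j$ are related by $\approx$, and neither are two of the $t^i$. Let $\mathcal U$ consist of all the $s^j$, together with those $t^i$ that are not related to any $s^j$.

To each $u\in\mathcal U$ we assign a loop $\omega(u)$ for $f$ and a loop $\omega'(u)$ for $g$. If $u=s^j$, put $\omega(u)=\omega_j$; otherwise let $\omega(u)$ be trivial. If $u\approx t^i$ for some $i$, then $u$ lands at $v'_i$ in a large model of $g$, and we let $\omega'(u)$ be the loop around $v'_i$ along the corresponding leg. Otherwise let $\omega'(u)$ be trivial.

Choose a finite family of leaves such that any two elements of $\mathcal U$ are separated by one of them. There are infinitely many choices for each pair. So we can arrange that the leaves do not involve elements of $\mathcal U$, that their landing points are distinct, and that they land outside the singular set, both for $f$ and for $g$. Passing to a model, we see that the intervals of addresses that they bound are pairwise nested or disjoint.

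As in~\eqref{eqn:product}, the loop $\lambda_\ell$ of each of these leaves is the ordered product of the $\omega(u)$ over its interval. The loop around $D$ is the product of all the $\omega(u)$. The same relations hold for $g$. Each interval, and likewise the set of all addresses, contains at most one $u\in\mathcal U$ that is not in a smaller interval. Working outwards, we can therefore express every $\omega(u)$ as a word in the loops $\lambda_\ell$ and the loop around $D$. The same word expresses $\omega'(u)$ in terms of the corresponding loops of $g$. In particular, $\omega'(u)$ does not depend on the model.

The loop around $D$ sends each letter to its successor. If $\ell$ has addresses $x<y$, then $\lambda_\ell$ sends $b$ to the unique letter $a$ such that $\{ax,by\}$ is a leaf. So these permutations are the same for $f$ and $g$. Hence $\omega(u)$ and $\omega'(u)$ induce the same permutation, for every $u$.

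A small loop around a singular value has non-trivial monodromy. Thus neither $\omega(u)$ nor $\omega'(u)$ is ever trivial, and $\approx$ matches the $s^j$ bijectively with the $t^i$.
\end{proof}

\section{Combinatorial rigidity}\label{sec:comb}

We keep the notation of the previous section. Fix a periodic address $u$. Let $Z$ be the forward orbit, under $f$, of $S(f)$ and the landing point of $u$, and define $Z'$ similarly for $g$. Enlarging $D$, $D'$ and $R_0$, we may assume that $Z\subset D\cap K$ and $Z'\subset D'\cap K'$. We add the orbit of $u$ to $\Sigma$ and to $\Sigma'$, and use one finite alphabet $B$ for both sets.

Suppose that $h$ is a homeomorphism with $h(\zeta)=\zeta'$, $h(v_j)=v'_j$ and $h_*(\omega_j)=\omega'_j$. Such homeomorphisms exist, as we see by mapping the legs of a model of $f$ to those of a model of $g$. By Proposition~\ref{prop:monodromy} and covering theory, there is a homeomorphism $h_1$ with
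\begin{equation}\label{eqn:lift}
 h\circ f=g\circ h_1\qquad\text{and}\qquad h_1(\zeta_a)=\zeta'_a\quad\text{for all }a\in\A .
\end{equation}
Corollary~\ref{cor:compatible} provides large models $F$ and $G$ with $h\circ F=G\circ H$. We call these a \emph{compatible pair}. The homeomorphism $H$ preserves digits, by Lemma~\ref{lem:angles}(a). So the angles $\alpha(s^j)$ define the same portrait in both models. By Lemma~\ref{lem:itineraries}, the two polynomials coincide.

Hence $\Phi=\phi_G^{-1}\circ\phi_F$ conjugates $F$ to $G$, and maps each ray to the ray at the same angle. In particular, $\Phi$ restricts to a bijection $\vartheta\colon Z\to Z'$. This bijection takes $f^n(v_j)$ to $g^n(v'_j)$ and matches the landing points of $\sigma^n(u)$, so it is independent of the pair.

Let $Y\subset Z$ be finite. Using the base paths of the two models, $\Phi$ induces an isomorphism
\[ \pi_1(\C\setminus Y,\zeta)\to\pi_1(\C\setminus\vartheta(Y),\zeta'). \]

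\begin{lem}[Independence of the models]\label{lem:class}
There are discs $\Delta$ and $\Delta'$, independent of $Y$, such that this isomorphism is the same for all compatible pairs on these discs.
\end{lem}
\begin{proof}
Take the discs so large that the models contain $\Sigma$ and $\Sigma'$. For $y\in Y$, choose an address $x_y$ in the orbit of $u$ or of some $s^j$ that lands at $y$. Also choose $x'_y\in\Sigma'$ that lands at $\vartheta(y)$ for $g$.

The loops along the legs of $F$ at the addresses $x_y$ generate the first group. They do not depend on $F$, since these legs are homotopic to coding curves of $f$. They are mapped to the loops along the legs of $G$ at the addresses $x_y$. Likewise, the loops along the legs of $G$ at the addresses $x'_y$ do not depend on $G$.

The legs of $G$ at $x_y$ and $x'_y$ end at the same point. So the two loops around $\vartheta(y)$ are conjugate by the ordered product of the loops at those addresses $x'_{\tilde y}$ that lie strictly between $x_y$ and $x'_y$. This expression depends only on the order of the addresses.
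\end{proof}

Let $\mathcal C(Y)$ denote the resulting isotopy class of homeomorphisms, relative to $Y$.

\begin{lem}[Invariance under lifting]\label{lem:invariance}
Let $Y\subset Z$ be a finite set containing $S(f)$. For every $h\in\mathcal C(Y\cup f(Y))$ there is $h_1\in\mathcal C(Y)$ with $h\circ f=g\circ h_1$.
\end{lem}
\begin{proof}
Isotopies relative to $Y\cup f(Y)$ lift to isotopies relative to $Y$. So we may assume that $h(\zeta)=\zeta'$, and that $h$ induces the isomorphism of Lemma~\ref{lem:class} for the set $Y\cup f(Y)$. Let $h_1$ be as in~\eqref{eqn:lift}, and take a large compatible pair for $h$ and $h_1$. Then $H=h_1$ on a disc containing $Y$, so these two maps are isotopic relative to $Y$.

By Lemma~\ref{lem:class}, there is an isotopy from $\Phi$ to $h$ relative to $Y\cup f(Y)$. We can choose it to move $\Phi(\zeta)$ along the image of the base path of $F$ to the zero ray, and then back along the base path of $G$ to $\zeta'$. Lift this isotopy under $F$ and $G$, starting at $\Phi$. The lifted isotopy is relative to $Y$. It ends at a lift of $h$, which preserves digits by Lemma~\ref{lem:angles}(b), and which therefore equals $H$. Thus $h_1$ is isotopic to $\Phi$ relative to $Y$.
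\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Fix one large compatible pair that is quasiconformal over $K$ and $K'$. It provides a $\kappa$-quasiconformal map $h_0$, for some $\kappa$, that belongs to $\mathcal C(Y)$ for all finite $Y\subset Z$.

By Lemma~\ref{lem:invariance}, for each finite $Y\supset S(f)$ there is a lift of $h_0$ in $\mathcal C(Y)$. Two lifts differ by an affine symmetry of $g$, so they coincide if they agree at two points. As $Z$ has at least two points, a single lift $h_1$ belongs to all the classes $\mathcal C(Y)$. It is again $\kappa$-quasiconformal. Continuing, we obtain $\kappa$-quasiconformal maps $h_n$, each belonging to all the classes, with
\[ h_n\circ f=g\circ h_{n+1}. \]

Lifting isotopies inductively, we see that $h_{n+1}$ is isotopic to $h_n$ relative to $f^{-n}(Y)$, for every finite $Y\subset Z$. So the sequence $(h_n)$ is eventually constant at each point of the dense set $\bigcup_nf^{-n}(Z)$. It therefore converges to a quasiconformal conjugacy $h$ between $f$ and $g$, with $h=\vartheta$ on $Z$. By Lemma~\ref{lem:linefields}, $h$ is affine.

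Finally, $h$ is determined by its values on the forward orbit of $S(f)$, which contains at least two points. So $h$ does not depend on the periodic address $u$, and it matches the landing points of all periodic filaments.
\end{proof}

\begin{remark}
Finiteness of $S(f)$ was needed only in Sections~\ref{sec:leaves} and~\ref{sec:comb}. Its essential use is in the proof of Proposition~\ref{prop:separation}, where it confines the separating pairs of rays to a finite alphabet that is independent of the model. We do not know whether Theorem~\ref{thm:comb} holds for infinite singular sets. Boundedness of $\P(f)$ is used throughout, and our method says nothing about unbounded singular orbits, such as those of recurrent exponential maps.
\end{remark}

\end{document}
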